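\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Def}{def}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uS}{\mathbb{S}^{n-1}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lex}{\lessapprox}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title[The uniqueness threshold for the isotropic $L_p$-Minkowski problem]{The uniqueness threshold for the isotropic $L_p$-Minkowski problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
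\subjclass[2020]{52A20, 35J96, 35A02, 52A23}
\keywords{$L_p$-Minkowski problem, uniqueness, nonuniqueness, log-concave measures}

\begin{abstract}
We show that, as $n\to\infty$, uniqueness for the isotropic $L_p$-Minkowski problem in $\R^n$ breaks down at
$p=-n-(c_*+o(1))\sqrt{n\log n}$, where $c_*=\min_{t>0}2t/\log(1+t^2)=2.485\ldots$.
Between this exponent and $-n$ the unit ball is the only solution, with no symmetry assumed.
Below it there are nonconstant solutions with the symmetry of a regular simplex.
Uniqueness is proved by comparing the solution with a Gaussian measure, and nonuniqueness by a variational argument.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{main}
 \det(\nabla^2h+hI)=h^{p-1}\qquad\text{on }\uS
\end{equation}
for the support function $h>0$ of a convex body $K\subset\R^n$, $n\ge3$.
It is Lutwak's $L_p$-Minkowski problem \cite{Lut} with constant data.
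For $p<1$, its solutions shrink homothetically under the flow by the power $1/(1-p)$ of the Gauss curvature.

The unit ball is always a solution.
There is no other for $-n<p<1$ \cite{BCD}, whereas ellipsoids solve the equation at $p=-n$ \cite{Cal}.
In the plane, Andrews \cite{And03} proved that uniqueness holds for $-7\le p<-2$ and fails for $p<-7$.
Table~\ref{tab} lists what was known for $n\ge3$, in terms of
\[ \delta=-n-p>0. \]
For further constructions of nonconstant solutions, see \cite{And00,Bif}.

\begin{table}[ht]
\caption{Earlier results on \eqref{main} with $p=-n-\delta$}\label{tab}
\small
\begin{tabular}{@{}lll@{}}
\hline
Range & Positive solutions & Reference\\
\hline
$\delta<\varepsilon_n$, not explicit & $h\equiv1$ & Liu--Lu \cite{LL}, Rajpal \cite{Raj}\\
$\delta\le\varepsilon_n$, of order $n^{-2}$ & $h\equiv1$ & Wan \cite{Wan}\\
$\delta\le1$ & $h\equiv1$ if $K$ is unconditional & Hu--Ivaki \cite{HI}\\
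$\delta$ just below $n+3$, $n\ge8$ & not unique & Liu--Lu \cite{LL}\\
$\delta>n+3$ & not unique & Du--Liu--Lu (see \cite{LL}), \cite{AR}\\
\hline
\end{tabular}
\end{table}

Thus the transition was only known to lie between $\delta\approx n^{-2}$ and $\delta\approx n$.
We determine it asymptotically, including the constant. Set
\begin{equation}\label{cstar}
 c_*=\min_{t>0}\frac{2t}{\log(1+t^2)}=2.485\ldots.
\end{equation}

\begin{theorem}\label{thm1}
For each $\eta\in(0,1)$ there is $n_\eta$ such that, if $n\ge n_\eta$ and
\[ -n-(1-\eta)c_*\sqrt{n\log n}\le p<-n, \]
then $h\equiv1$ is the only positive solution of \eqref{main}.
\end{theorem}

\begin{theorem}\label{thm2}
For each $\eta\in(0,1)$ there is $n_\eta$ such that, if $n\ge n_\eta$ and
\[ p\le-n-(1+\eta)c_*\sqrt{n\log n}, \]
then \eqref{main} has a nonconstant positive solution with the symmetry of a regular simplex, and one with the symmetry of a cube.
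\end{theorem}

Applying \cite[Theorem 1.1]{LL} in the finitely many remaining dimensions, we see that uniqueness holds for $0<\delta\le c\sqrt{n\log n}$ and all $n\ge3$, with an absolute constant $c>0$.
The theorems are asymptotic. We do not compute $n_\eta$, and the exact threshold in a fixed dimension, such as $n=3$, remains open.

The proof of Theorem~\ref{thm1} shows that a log-concave measure attached to $K$ has Gaussian marginals up to height about $\sqrt{\log n}$.
Moving mass of the polar body to distance $t\sqrt n$ then costs entropy about $t\sqrt{n\log n}$, while the equation returns only $\frac\delta2\log(1+t^2)$. This is the origin of \eqref{cstar}.

Several ideas are taken from earlier work.
The isotropy identity \eqref{iso} is central in \cite{HI,LL,Raj,Wan}, and our last step, like \cite{Wan}, combines it with a Poincar\'e inequality.
The treatment of the Hessian in \eqref{BL} comes from the theory of moment measures \cite{Kl14,Fa19,CK}, and the entropy bound in Lemma~\ref{hess} follows \cite{LNP}.
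Lemma~\ref{deficit} builds on the Gaussian comparison of Bizeul and Klartag \cite{BK} and on \cite{FIL}.
Lemma~\ref{tails} is in the spirit of Paouris' inequality \cite{Pao}, and Lemma~\ref{mixture} in that of \cite{ELS}.

Section~\ref{sec2} collects the results that we quote. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{sec3} and~\ref{sec4}, respectively.

\section{Preliminaries}\label{sec2}

We write $\sigma$ for the uniform probability measure on $\uS$, $\gamma$ for the standard Gaussian measure, $D$ for Euclidean derivatives, and $y_e=\ip ye$ for a unit vector $e$.
For matrices, $|A|$ is the Hilbert--Schmidt norm and $\|A\|$ is the operator norm.

Positive solutions of \eqref{main}, even in the weak sense, are smooth and uniformly convex \cite[Proposition 1.2]{CW}.
For $p<-n$ they satisfy \cite[Corollary 2.2]{LL}
\begin{equation}\label{iso}
 \int x\otimes x\,h^p\dd\sigma=\frac In\int h^p\dd\sigma .
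\end{equation}

\begin{lemma}\label{lc}
Let $\xi\in\R^k$, $k\le n$, have a log-concave density $f$ and covariance $\Sigma$. With absolute constants $C$:
\begin{enumerate}
\item[(a)] $\Var g(\xi)\le C\log n\,\|\Sigma\|\,\E|Dg(\xi)|^2$ for locally Lipschitz $g$ \cite{Kl23};
\item[(b)] $\sup f\le C^k(\det\Sigma)^{-1/2}$ \cite{KL};
\item[(c)] every nonzero seminorm satisfies $\E\|\xi\|^{2t}\le C^t(\E\|\xi\|^t)^2$ for $t\ge1$, and $\PP(\|\xi\|\le s\,\E\|\xi\|)\le Cs$ for $s>0$ \cite[Section 2.4]{BGVV}.
\end{enumerate}
\end{lemma}

For a probability density $\rho$, let $b_\rho$ be its barycenter and $\Ent\rho=-\int\rho\log\rho$.
We denote relative entropy by $\KL$, mutual information by $\mathcal I$, and the Wasserstein distances by $\mathcal W_1,\mathcal W_2$.
Let $\mathcal C(\rho_1,\rho_2)$ be the maximum of $\E\ip{\xi_1}{\xi_2}$ over all couplings.
Talagrand's inequality states that the deficit
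\begin{equation}\label{defdef}
 \Def(\rho)=\KL(\rho\|\gamma)-\tfrac12\mathcal W_2(\rho,\gamma)^2=\mathcal C(\gamma,\rho)-n+\Ent\gamma-\Ent\rho
\end{equation}
is nonnegative.
Applying it to conditional laws shows that orthogonal projections do not increase the deficit.

\begin{lemma}\label{tal}
The following hold for densities on $\R^n$ with finite entropy and second moment.
\begin{enumerate}
\item[(a)] $\mathcal C(\rho_1,\rho_2)\ge\ip{b_{\rho_1}}{b_{\rho_2}}+\Ent\rho_1+\Ent\rho_2-n\log2\pi$ \cite{Fa18}.
\item[(b)] If $\rho$ is centered and has Poincar\'e constant $C_P$, then $\KL(\rho\|\gamma)\le C(1+C_P)\Def(\rho)$ \cite[Theorem 1]{Mik}.
\end{enumerate}
\end{lemma}

The F\"ollmer process of $\rho$ (see \cite{Leh,Mik}) is a Brownian bridge $(\xi_t)_{t\le1}$ from $0$ to a random point $\xi_1\sim\rho$.
In its own filtration $(\mathcal F_t)$ there is a Brownian motion $W$ such that
\begin{equation}\label{foll}
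\begin{gathered}
 \xi_t=W_t+\int_0^tv_s\dd s,\qquad \int_0^1\E|v_s|^2\dd s=2\KL(\rho\|\gamma),\\
 \xi_1=b_\rho+\int_0^1\Gamma_t\dd W_t,\qquad \Gamma_t=\frac{\Cov(\xi_1\mid\xi_t)}{1-t}.
\end{gathered}
\end{equation}

\begin{lemma}\label{bk}
Let $n$ be large, $t_0=(\log n)^{-5}$, and let $\rho$ be log-concave and centered with covariance $I$.
Outside an event $\Omega\in\mathcal F_{t_0}$ of probability at most $n^{-100}$, we have $\Gamma_t\ge I/2$ for all $t\le t_0$.
\end{lemma}

\begin{proof}
We have $(1-t)\Gamma_t=A_{t/(1-t)}$, where $A$ is the covariance process of stochastic localization.
By \cite[Proposition 2.3]{BK}, in dimension $N$ one has $A_s\ge I/2$ for all $s\le T_N$ with probability at least $1-Ce^{-c/T_N}$, where $c/\log^2N\le T_N\le C/\log N$.
(Compact support, assumed there, is removed by truncation.)
Apply this to the product of $\rho$ with an isotropic cube, choosing $\log N\approx\log^2n$.
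\end{proof}

\section{Uniqueness}\label{sec3}

Fix $\eta\in(0,1)$.
In this section we take a sequence of dimensions $n\to\infty$ and, in each, a positive solution with
\[ p=-n-\delta,\qquad 0<\delta\le(1-\eta)c_*\sqrt{n\log n},\qquad \epsilon=\delta/n. \]
We write $u\lex v$ if $u\le n^{o(1)}v$, uniformly in auxiliary vectors, levels and measures, and $u=\tO(v)$ if $|u|\lex v$.
Thus $\delta\lex\sqrt n$ and $\epsilon^2n\lex1$.
A quantity is \emph{negligible} if it is $O(n^{-j})$ for every $j$.
Constants may depend on $\eta$, and $n$ is always large.

Dilate $K$ so that $\int h^{p+2}\dd\sigma=\int h^p\dd\sigma$, and extend $h$ to be $1$-homogeneous on $\R^n$. Put
\[ \psi=h^2/2,\qquad R=2\psi,\qquad H=D^2\psi,\qquad \theta(y)=R(y)/|y|^2. \]
Since $\det H=h^{n+1}\det(\nabla^2h+hI)$ on $\uS$, the equation becomes
\begin{equation}\label{MA}
 \log\det H=w:=c_0-\tfrac\delta2\log\theta
\end{equation}
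for a constant $c_0$.
Let $\varphi$ be the Legendre transform of $\psi$, let $X$ have density $e^{-\varphi}/Z_\varphi$, and put $Y=D\varphi(X)$.
Then $X=D\psi(Y)$ and $\ip XY=2\varphi(X)=R(Y)$.
We compare the law $\mu$ of $Y$ with a log-concave probability measure $\nu$:
\[ \dd\mu=Z_\varphi^{-1}e^{-\psi+w}\dd y,\qquad \dd\nu=Z_\psi^{-1}e^{-\psi}\dd y. \]
Under both, $R$ has the $\chi^2_n$ distribution and is independent of $x=y/|y|$.
The law of $x$ is proportional to $h^p\sigma$ and to $h^{-n}\sigma$, respectively.
Functions of $y$ are evaluated at $Y$ inside expectations, and an event such as $\{h<t\}$ refers to $h(x)$.
Set $M=\E H$. By \eqref{iso} and integration by parts,
\begin{equation}\label{basic}
\begin{gathered}
 \E\theta=1,\qquad \E\,x\otimes x=I/n,\qquad \E Y=0,\qquad \E X\otimes Y=I,\\
 \E Df=\E[(X-Dw)f].
\end{gathered}
\end{equation}
All integrations by parts below involve functions that are homogeneous of bounded degree near the origin, so the origin contributes nothing.

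The theorem rests on two lemmas. Put $\tau=n^{-3/5}$.

\begin{lemma}\label{A}
The probability $\mu(h<1-\tau/2)$ is negligible. Moreover,
\[ \int h^{-n}\dd\sigma\ge e^{-n^{o(1)}},\qquad \|M\|+\|\Cov\nu\|\lex1,\qquad n^{-1}\le h\lex\sqrt n\ \text{ on }\uS. \]
\end{lemma}

\begin{lemma}\label{B}
The conclusions of Lemma~\ref{A} imply that $h$ is constant for all large $n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If the theorem were false, we could choose the sequence to consist of nonconstant solutions, since $1$ is the only constant solution.
This contradicts Lemmas~\ref{A} and~\ref{B}.
\end{proof}

\subsection{Uniform estimates}

\begin{lemma}\label{mom}
For each fixed $j\in\mathbb Z$ we have $\E\theta^{j/2}\le C_j$.
\end{lemma}

\begin{proof}
Let $\xi$ be uniform in the polar body of $K$, and let $I_t=\E|\xi|^t$.
In polar coordinates,
\[ \E\theta^{j/2}=\frac{n+\delta-j}{n+\delta}\,\frac{I_{\delta-j}}{I_\delta}. \]
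Rescale temporarily so that $I_\delta=1$.
It suffices to prove $I_{\delta-j}\le C_j$, because the cases $j=\pm2$ then show that the two normalizations differ by a bounded factor.
If $|j|\le\delta$, this follows from H\"older's inequality and $I_{2\delta}\le C^\delta$.

Let $|j|>\delta$. By Lemma~\ref{lc}(c), the positive moments of $|\xi|$ of order at most $2|j|$ are comparable to $1$.
By \eqref{iso}, $\E[\xi_e^2|\xi|^{\delta-2}]=1/n$.
With probability at least $1/2$ we have both $\xi_e^2\ge c\,\E\xi_e^2$ and $c_j\le|\xi|\le C_j$.
Hence $\E\xi_e^2\le C_j/n$ for every $e$.
As $I_2\ge c_j$, at least $c_jn$ eigenvalues of $\Cov\xi$ exceed $c_j/n$.
Lemma~\ref{lc}(b), applied to the projection onto the corresponding eigenvectors, gives $\PP(|\xi|\le t)\le(C_jt)^{c_jn}$.
This bounds the negative moments.
\end{proof}

The operator $Lf=H^{ij}f_{ij}-\ip y{Df}$, where $(H^{ij})=H^{-1}$, is symmetric in $L^2(\mu)$.
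The Brascamp--Lieb inequality \cite{BL} for $e^{-\varphi}$ reads
\[ \Var f\le\E H^{ij}f_if_j=-\E fLf. \]
Differentiating \eqref{MA} twice and using the $0$-homogeneity of $H$, we obtain $LH=Q+D^2w$, where $Q_{ab}=H^{ik}H^{jl}\psi_{ija}\psi_{klb}$ is positive semidefinite. Therefore
\begin{equation}\label{BL}
\begin{gathered}
 \E Q=-\E D^2w,\qquad \E|H-M|^2\le-\E\ip H{D^2w},\\
 \Var H_{ee}\le-\E H_{ee}w_{ee}.
\end{gathered}
\end{equation}

Until the end of Section~\ref{sec:crit} we use linear coordinates in which $\Cov X=I$.
That is, with $B$ the inverse of the original covariance of $X$, we replace $y$ by $B^{-1/2}y$ and $X$ by $B^{1/2}X$, and keep the names of all objects.
The relations \eqref{MA}--\eqref{BL} remain valid, with a new $c_0$ and with
\begin{equation}\label{newiso}
 \theta=\frac R{\ip{By}y},\qquad x=\frac{B^{1/2}y}{|B^{1/2}y|},\qquad \E[\theta\,Y\otimes Y]=B^{-1}.
\end{equation}
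Direct differentiation gives
\begin{equation}\label{Dw}
\begin{split}
 Dw&=\frac\delta R\big(\sqrt{R\theta}\,B^{1/2}x-X\big),\\
 -D^2w&=\frac\delta R\Big(H-\theta B+2\theta\,B^{1/2}x\otimes B^{1/2}x-\frac2RX\otimes X\Big).
\end{split}
\end{equation}
The last bracket is $0$-homogeneous, hence independent of $R$, and $\E[\delta/R]=\epsilon':=\delta/(n-2)$. Define
\[ m=\E X,\qquad \beta=\frac{\tr B}n,\qquad d=1+\delta(1-\beta)_+\lex\sqrt n. \]

\begin{lemma}\label{hess}
We have
\begin{gather}
 \|M-I\|+|m|\lex\epsilon,\qquad B\le(1+n^{-1+o(1)})M,\qquad \tr(M-I)=\tO(d),\label{M}\\
 |y|^2/(4n)\le R(y)\le4n|y|^2,\label{poly}\\
 \KL(X\|\gamma)\lex d,\qquad \KL(X_e\|\gamma)\lex n^{-1/2}\quad\text{for every }e.\label{ent}
\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{mom}, \eqref{basic} and H\"older's inequality give
\begin{equation}\label{hold}
 \|\E[\theta^{\pm1}x\otimes x]\|\lex1/n.
\end{equation}
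Thus \eqref{BL} and \eqref{Dw} yield $0\le\E Q\le\epsilon'\big(M-(1-n^{-1+o(1)})B\big)$, which proves the bound for $B$.

Let $\Lambda=\|\E\,Dw\otimes Dw\|$. By \eqref{basic}, $m=\E Dw$ and $M=I-\Cov(Dw,X)$, so $|m|$ and $\|M-I\|$ are at most $\sqrt\Lambda$.
By \eqref{Dw} and \eqref{hold},
\[ \Lambda\lex\epsilon^2(1+\|B\|+|m|^2)\lex\epsilon^2(1+\Lambda). \]
Hence $\Lambda\lex\epsilon^2$, and in particular $\E|Dw|^2\lex1$. Next,
\begin{equation}\label{trQ}
 \E\tr Q=-\E\ip{Dw}{X-Dw}=\tr(M-I)-|m|^2+\E|Dw|^2,
\end{equation}
while $0\le\E\tr Q\le\epsilon'(\tr M-n\beta+n^{o(1)})\lex d$. This proves \eqref{M}.

In law, $X=r\xi$ with $\xi$ uniform in $K$ and $r\sim\chi_{n+2}$ independent of $\xi$.
So $\Sigma=\Cov\xi=(1+o(1))I/n$ and $|\E\xi|=o(n^{-1/2})$.
The body $\Sigma^{-1/2}(K-\E\xi)$ has inradius at least $1$ and circumradius at most $n+1$ about the origin \cite[Section 3.2]{BGVV}. This gives \eqref{poly}.

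Put $V=\E|H-M|^2$. By \eqref{BL}, \eqref{Dw} and Lemma~\ref{mom},
\begin{align*}
 V&\le\epsilon'\,\E\big[|H|^2-\theta\ip HB+4\theta\|H\|\big]\\
 &\le\epsilon'\big(V+\ip M{M-B}+C\sqrt{nV}+C\big).
\end{align*}
As $\ip M{M-B}=n(1-\beta)+\tO(\epsilon n)$, we get $V\lex d$.
Likewise $\Var H_{ee}\le\epsilon'\,\E[H_{ee}^2+4\theta H_{ee}]$. Consequently
\begin{equation}\label{stein}
 \E|H-I|^2\lex d,\qquad \E(H_{ee}-1)^2\lex\epsilon.
\end{equation}

Let $G\sim\gamma$ be independent of $X$, and let $J(t)$ be the Fisher information of $X^t=\sqrt t\,X+\sqrt{1-t}\,G$ relative to $\gamma$.
For a test vector field $f$, evaluated at $X^t$, \eqref{basic} and Gaussian integration by parts give
\begin{align*}
 \E[\ip{X^t}f-\operatorname{div}f]&=\sqrt t\,\E\ip{Dw}f+t\,\E\ip{H-I}{Df}\\
 &=\E\Big\langle\sqrt t\,Dw+\frac t{\sqrt{1-t}}(H-I)G,\,f\Big\rangle.
\end{align*}
Hence $J(t)\le2t\,\E|Dw|^2+2t^2(1-t)^{-1}\E|H-I|^2$.
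Also $J(t)\le J(1)=\E|Y-X|^2\le n^3$ by \eqref{poly}.
Split de Bruijn's formula $\KL(X\|\gamma)=\int_0^1J(t)\dd t/(2t)$ at $t=1-n^{-10}$, and use \eqref{stein}. This proves the first bound in \eqref{ent}.
The same computation for $X_e$, with $w_e$ and $H_{ee}$ in place of $Dw$ and $H$, proves the second.
\end{proof}

\subsection{Comparison with the Gaussian measure}

From now on,
\[ a=(1-\eta/4)\sqrt{\log n}. \]

\begin{lemma}\label{bary}
Every probability measure $\rho$ with $\KL(\rho\|\nu)<\infty$ satisfies
\begin{equation}\label{bar}
 a|b_\rho|\le\KL(\rho\|\nu)+\tO(d).
\end{equation}
Moreover,
\begin{equation}\label{dens}
 \log Z_\psi\ge\frac n2\log2\pi-\tO(d),\qquad \log\frac{\dd\mu}{\dd\nu}\le-\frac\delta2\log\theta+\tO(d).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ent}, $\log Z_\varphi=\Ent X-n/2=\frac n2\log2\pi+\tO(d)$.
Also $\E w=\E\log\det H\le\tr(M-I)\lex d$. Thus
\[ \log Z_\psi\ge\Ent\mu-\E\psi=\log Z_\varphi-\E w \]
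gives the first part of \eqref{dens}.
In particular $D_0:=n\log2\pi-\log(Z_\varphi Z_\psi)\lex d$.

The Gaussian tail at $a$ is $n^{-(1-\eta/4)^2/2+o(1)}$.
Relative entropy dominates squared Hellinger distance, so \eqref{ent} implies $\PP(X_e>a)\ge1/n$ for every $e$.
Choose $e$ with $\ip{b_\rho}e=|b_\rho|$, and let $\rho_1$ be the law of $X$ given $X_e>a$. By Young's inequality,
\begin{align*}
 \mathcal C(\rho_1,\rho)&\le\int\varphi\dd\rho_1+\int\psi\dd\rho\\
 &\le\Ent\rho_1+\log n+\Ent\rho+\KL(\rho\|\nu)-\log(Z_\varphi Z_\psi).
\end{align*}
Lemma~\ref{tal}(a) now gives $a|b_\rho|\le\KL(\rho\|\nu)+D_0+\log n$, which proves \eqref{bar}.

Taking $\rho=\nu$ shows $D_0\ge-\log n$, so $\log(Z_\psi/Z_\varphi)\lex d$.
Finally, $c_0=\E w+\frac\delta2\E\log\theta\le\E w\lex d$. This proves the rest of \eqref{dens}.
\end{proof}

\begin{lemma}\label{deficit}
If $k=\KL(\rho\|\nu)<\infty$, then $\Def(\rho)+\mathcal W_1(\rho,\gamma)\lex k+d$.
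\end{lemma}

\begin{proof}
Realize $\hat X=X-m$ as the endpoint of its F\"ollmer process. With $t_0$ and $\Omega$ as in Lemma~\ref{bk}, put
\[ G=W_1,\qquad \lambda=t_0/4,\qquad \Theta=\int_0^1\Gamma_t\dd t+2\lambda\mathbf 1_\Omega I\ge2\lambda I. \]
By \eqref{foll} and \eqref{ent}, $\int_0^1\E|\Gamma_t-I|^2\dd t=\E|\hat X-G|^2\lex d$.
Also $\int_0^1\E\tr(\Gamma_t-I)\dd t=-\frac12\E|\hat X-G|^2$.
So both $\E|\Theta-I|^2$ and $\E\tr(\Theta-I)$ are $\tO(d)$.

Let $F(N)=\tr N-n-\log\det N\ge0$ for positive definite $N$.
Write $\Theta=\lambda I+(1-\lambda)\Theta'$, so that $\Theta'\ge\lambda I$.
Using $F(\Theta'^{1/2}N\Theta'^{1/2})\ge0$ and $\log t\ge(t-1)-(t-1)^2/t$, we obtain
\begin{equation}\label{matrix}
\begin{split}
 \ip\Theta N-n-\log\det N&\ge\lambda F(N)+(1-\lambda)\log\det\Theta'\\
 &\ge\lambda F(N)+\tr(\Theta-I)-2\lambda^{-1}|\Theta-I|^2.
\end{split}
\end{equation}

Let $T$ be the Brenier map from $\gamma$ to $\rho$, and let $T_s$ be its image under the Ornstein--Uhlenbeck semigroup at time $s>0$. Both are evaluated at $G$.
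The distributional derivative of $T$ dominates the almost everywhere derivative.
So McCann's change of variables formula \cite{McC} and the concavity of $\log\det$ give
\[ J_s:=\E\log\det DT_s-\Ent\rho+\Ent\gamma\ge-ns. \]
By \eqref{poly} and the entropy inequality, $\E|T_s|^2\le\int|y|^2\dd\rho\le Cn(n+k)$.
The Clark--Ocone formula and Gaussian integration by parts show that
\begin{align*}
 \E\ip\Theta{DT_s}&=\E\ip{\hat X}{T_s}+\frac{2\lambda}{1-t_0}\E\big[\mathbf 1_\Omega\ip{W_1-W_{t_0}}{T_s}\big]\\
 &\le\E\ip{\hat X}{T_s}+1+k.
\end{align*}
As $s\to0$, $T_s\to T$ in $L^2$. By Young's inequality and Lemma~\ref{bary},
\[ \E\ip{\hat X}T\le\frac n2+\int\psi\dd\rho+|m||b_\rho|\le n+\Ent\rho-\Ent\gamma+2k+\tO(d). \]
Taking expectations in \eqref{matrix} with $N=DT_s$, we conclude that
\[ \limsup_{s\to0}\big(\lambda\,\E F(DT_s)+J_s\big)\le3k+\tO(d). \]
By \eqref{defdef}, $\E F(DT_s)+J_s\to\Def(\rho)$.
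Since $J_s\ge-ns$, both $\Def(\rho)$ and $\limsup\E F(DT_s)$ are $\lex k+d$.

Finally, $|N-I|\le C(1+F(N))$.
Pisier's inequality \cite{Pis} gives $\E|T_s-G-b_\rho|\le\frac\pi2\E|DT_s-I|$.
Letting $s\to0$ and using \eqref{bar}, we obtain the bound for $\mathcal W_1$.
\end{proof}

We next bound the mass of the cones
\[ A_s=\{\kappa\ge1+s/n\},\qquad \kappa(y)=\ip{My}y/R(y). \]
By \eqref{M} and \eqref{poly},
\begin{equation}\label{thk}
 \theta^{-1}\le(1+n^{-1+o(1)})\kappa,\qquad \kappa\le5n.
\end{equation}
Put $g(z)=2\varphi(z)-\ip{M^{-1}z}z$ and $\omega=\E|M^{1/2}Y-M^{-1/2}X|^2$. By \eqref{M},
\begin{equation}\label{omega}
 \E g(X)=\tO(d),\qquad \omega=n(\E\kappa-1)+\tO(d).
\end{equation}

\begin{lemma}\label{tails}
There is $s_0\lex d^2+\sqrt\omega$ such that, for each fixed $c>0$, the quantities
\[ \mu(A_{s_0}\setminus A_{n^{1-c}}),\qquad \mu(A_{n^{1+c}}),\qquad \nu(A_{n^{1+c}}) \]
are negligible.
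Every fixed positive moment of $|y|^2/n$ under $\mu$ or $\nu$ is $\lex1$, and $\beta^{-1}\lex1$.
\end{lemma}

\begin{proof}
Since $Dg(X)=2(Y-M^{-1}X)$, Lemma~\ref{lc}(a) gives $\Var g(X)\lex\omega$.
Young's inequality gives, for all $y,z$,
\[ \ip{My}y-R(y)\le g(z)+|M^{1/2}(y-M^{-1}z)|^2\le g(z)+C|y-z|^2+\tO(\epsilon^2)|z|^2. \]
Let $k=-\log\nu(A_s)$.
By Lemma~\ref{deficit} and \eqref{ent}, we can couple $Y'\sim\nu(\cdot\mid A_s)$ with $X$ so that $\E|Y'-X|\lex k+d$.
With positive probability, the four bounds
\[ R(Y')\ge n/2,\qquad |X|^2\le20n,\qquad |Y'-X|\lex k+d,\qquad g(X)\lex d+\sqrt\omega \]
hold together. Hence $\sqrt s\le\ell(k+d+\omega^{1/4})$ for some $\ell=n^{o(1)}$, $\ell\ge1$.

Enlarge $\ell$ to dominate the error terms in \eqref{dens} and \eqref{thk}, and set $\sqrt{s_0}=4\ell^2(d+\omega^{1/4})\log^2n$.
For $s\ge s_0$ we get
\[ \nu(A_s)\le e^{-\sqrt s/(2\ell)},\qquad \mu(A_s\setminus A_{2s})\le\exp\Big(\frac\delta2\log\Big(1+\frac{2s}n\Big)-\frac{\sqrt s}{4\ell}\Big). \]
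The first term of the last exponent is $o(\sqrt s/\ell)$ if $s\le n^{1-c}$ or $s\ge n^{1+c}$.
There are only $O(\log n)$ relevant dyadic values of $s$, by \eqref{thk}.
Summing over them and using \eqref{omega}, we find $\omega\lex n+s_0\lex n+\sqrt\omega$.
So $s_0\lex n$, and the three quantities are negligible.
The moment bounds follow from $|y|^2\le2R\kappa$.
Lastly, $n/\beta\le\tr B^{-1}=\E\theta|Y|^2\lex n$.
\end{proof}

\subsection{Gaussian mixtures}

A measure with small deficit is close to a mixture of Gaussians whose center carries little information.
We need the following form of this fact.

\begin{lemma}\label{mixture}
Let $Y\sim\rho$, where $\Def(\rho)\lex\sqrt n$ and $\E|Y|^2\lex n$.
On an enlarged probability space there is a random vector $U$ with $\mathcal I(Y;U)\lex n^{0.4}$ such that $b=\E[Y\mid U]$ satisfies
\begin{equation}\label{quad}
 \E\big|\ip{NY}Y-\tr N-\ip{Nb}b\big|\lex n^{0.95}
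\end{equation}
for every fixed symmetric matrix $N$ with $\|N\|\le2$.
\end{lemma}

\begin{proof}
Let $Y=\xi_1$ be the endpoint of the F\"ollmer process, and put $\bar v=Y-W_1=\int_0^1v_s\dd s$. Then
\[ \int_0^1\E|v_s-\bar v|^2\dd s=2\KL(\rho\|\gamma)-\E|Y-W_1|^2\le2\Def(\rho). \]
Choose $t\in[\frac12n^{-0.4},n^{-0.4}]$ with $\E|v_t-\bar v|^2\lex n^{0.9}$.
The Gaussian vector $G=(W_1-W_t)/\sqrt{1-t}$ is independent of $\mathcal F_t$, and $\E|G-W_1|^2\le Ctn$.
The best $\mathcal F_t$-measurable approximation of $Y-G$ is $b_1=\E[Y\mid\xi_t]$. Hence
\[ \E|Y-G-b_1|^2\lex n^{0.9},\qquad \mathcal I(Y;\xi_t)\le\frac{t\,\E|Y|^2}{2(1-t)}\lex n^{0.6}. \]

To lower the information, observe $U_s=sb_1+W'_s$ for $s\le u:=n^{-0.6}$, with an independent Brownian motion $W'$.
Put $U=U_u$. Then $b=\E[b_1\mid U]$ and
\[ \mathcal I(Y;U)\le\mathcal I(b_1;U)\le\tfrac u2\E|b_1|^2\lex n^{0.4}. \]
By the innovation theorem, $G'=u^{-1/2}\big(U-\int_0^u\E[b_1\mid U_s]\dd s\big)$ has law $\gamma$.
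It is a function of $(U_s)_{s\le u}$, so $\mathcal I(G';\xi_t)\le\mathcal I(b_1;U)$. Moreover,
\[ \E\ip{G'}{b_1}=u^{-1/2}\int_0^u\E\big|b_1-\E[b_1\mid U_s]\big|^2\dd s\ge\sqrt u\,\E|b_1-b|^2. \]
Couple optimally the conditional laws of $G'$ and $Y$ given $\xi_t$, apply Lemma~\ref{tal}(a) to them, and average. This gives
\[ \mathcal C(\gamma,\rho)\ge\E\ip{G'}{b_1}+n+\Ent\rho-\Ent\gamma-\mathcal I(G';\xi_t)-\mathcal I(Y;\xi_t). \]
By \eqref{defdef}, $\E\ip{G'}{b_1}\lex n^{0.6}$, and so $\E|b_1-b|^2\lex n^{0.9}$.

Thus $\E|Y-b-G|^2\lex n^{0.9}$, with $G$ independent of $U$.
Replacing $Y$ by $b+G$ in \eqref{quad} costs $\tO(n^{0.95})$.
The remaining terms $\ip{NG}G-\tr N$ and $2\ip{Nb}G$ have $L^1$ norm $\lex\sqrt n$.
\end{proof}

\begin{lemma}\label{cost}
Let $A$ be a cone with $\mu(A)\ge n^{-j}$ for a fixed $j$.
Then Lemma~\ref{mixture} applies to $\rho=\mu(\cdot\mid A)$.
Outside an event of probability $\lex n^{-0.01}$, the conditional law $\rho_U$ of $Y$ given $U$ satisfies
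\begin{equation}\label{gain}
 \KL(\rho_U\|\nu)\le(1-\eta)\sqrt{\beta^{-1}\ip{Bb}b\log n}+n^{0.47}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dens} and \eqref{thk}, $\KL(\rho\|\nu)\lex\sqrt n$.
So Lemmas~\ref{deficit} and~\ref{tails} verify the hypotheses of Lemma~\ref{mixture} for $\rho$, and also for $\nu$.
Under $\nu$, \eqref{quad} with $N=B$ shows that $\theta^{-1}\ge\beta-n^{-0.04}$ with probability at least $1/2$.
Since $\beta^{-1}\lex1$,
\[ \log\int\theta^{-\delta/2}\dd\nu\ge\frac\delta2\log\beta-\tO(n^{0.46}). \]
Now $\dd\mu/\dd\nu$ is proportional to $\theta^{-\delta/2}$, whence
\[ \KL(\rho_U\|\nu)\le\KL(\rho_U\|\rho)+\frac\delta2\,\E\Big[\log\frac{\ip{BY}Y}{\beta R}\,\Big|\,U\Big]+\tO(n^{0.46}). \]
By Markov's inequality, outside an event of the stated probability,
\begin{gather*}
 \KL(\rho_U\|\rho)\le n^{0.41},\qquad \E\big[|\log(R/n)|\mid U\big]\le n^{-0.4},\\
 \E[\ip{BY}Y\mid U]\le n\beta+\ip{Bb}b+n^{0.96}.
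\end{gather*}
Jensen's inequality then gives
\[ \KL(\rho_U\|\nu)\le\frac\delta2\log\Big(1+\frac{\ip{Bb}b}{n\beta}\Big)+n^{0.47}. \]
By \eqref{cstar}, $\frac\delta2\log(1+t^2)\le\delta t/c_*\le(1-\eta)t\sqrt{n\log n}$, and \eqref{gain} follows.
\end{proof}

\subsection{The critical scale}\label{sec:crit}

We would like to compare \eqref{gain} with \eqref{bar}, but the error $d$ in \eqref{bar} might be of order $\sqrt n$.
The next lemma excludes this. Put $c_1=\eta/200$.

\begin{lemma}\label{stage}
We have $1-\beta\lex n^{-c_1}$, and hence $d\lex n^{1/2-c_1}$.
\end{lemma}

\begin{proof}
We first show that most marginals of $\nu$ are almost Gaussian.
Let $\nu_0$ be the projection of $\nu$ onto the span of the eigenvectors of $\Cov\nu$ whose eigenvalues exceed a large constant $C_0$, and let $k$ be the dimension of this span.
By Lemma~\ref{lc}(b), $r=(\Ent\nu_0-\Ent\gamma)/k\ge1$ if $k>0$.
Talagrand's inequality for the dilate of $\nu_0$ by $e^{-r}$ gives $\mathcal C(\gamma,\nu_0)\ge ke^r$. Therefore
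\[ k/2\le k(e^r-1-r)\le\Def(\nu_0)\le\Def(\nu)\lex\sqrt n. \]
Let $P$ be the orthogonal projection onto the complement of these eigenvectors and of $b_\nu$.
The image of $\nu$ under $P$ is centered and has covariance at most $C_0I$.
Lemmas~\ref{lc}(a) and~\ref{tal}(b), with Talagrand's inequality, give a coupling of $Y'\sim\nu$ and $G\sim\gamma$ such that
\[ \mathcal E=\E\big[P(Y'-G)\otimes P(Y'-G)\big]\qquad\text{has}\qquad\tr\mathcal E\lex\sqrt n. \]

Let $e$ be a unit vector in the range of $P$. We claim that
\begin{equation}\label{laplace}
 \ip{\mathcal Ee}e\le2n^{-1/2+4c_1}\quad\Longrightarrow\quad\int e^{ay_e}\dd\nu\le Cn.
\end{equation}
Put $t_1=(1-\eta/6)\sqrt{\log n}$ and $t_2=(1-\eta/8)\sqrt{\log n}$.
We have $\PP(|Y'_e-G_e|\ge1)\le2n^{-1/2+\eta/50}$, while $\PP(G_e>t_2+1)\ge n^{-1/2+\eta/16+o(1)}$.
Hence $\log\nu(y_e>t_i)=-t_i^2/2+o(\log n)$ for $i=1,2$.
The function $t\mapsto\log\nu(y_e>t)$ is concave, so $\nu(y_e>t)\le e^{-t_1(t-t_2)}$ for $t\ge t_2$.
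Since $t_1-a=\frac\eta{12}\sqrt{\log n}$ and $at_2\le\log n$, the claim follows.

Apply Lemma~\ref{cost} to $\rho=\mu$, and set
\[ S=B(B+\eta\beta I)^{-1},\qquad z=PSb. \]
By \eqref{newiso} and \eqref{hold}, $\E\,b\otimes b\le\E\,Y\otimes Y\le n^{o(1)}B^{-1}$.
As $SB^{-1}S\le(\eta\beta)^{-1}I$, we have $\|\E\,Sb\otimes Sb\|\lex1$.
Thus $\E\ip{\mathcal Ez}z\lex\sqrt n$ and $\E|Sb-z|^2\lex\sqrt n$.
Outside an event of probability $\lex n^{-c_1}$, \eqref{gain} therefore holds together with
\[ |b|^2\le n^{1+c_1},\qquad \ip{\mathcal Ez}z\le n^{1/2+c_1},\qquad |Sb-z|^2\le n^{1/2+c_1}. \]
Suppose that, in addition, $\ip{Sb}b\ge n^{1-c_1}$.
Then $\ip zb=(1+o(1))\ip{Sb}b$, so $|z|^2\ge\frac12n^{1-3c_1}$, and \eqref{laplace} applies to $e=z/|z|$.
Since $0\le S\le I$, we also have $|z|^2\le\ip{Sb}b$. The entropy inequality gives
\[ (1-o(1))\,a\sqrt{\ip{Sb}b}\le a\ip eb\le\KL(\rho_U\|\nu)+\log(Cn). \]
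Combine this with \eqref{gain} and $1-\eta<(1-\eta/4)^2$.
Whether or not $\ip{Sb}b\ge n^{1-c_1}$, we obtain, outside the exceptional event,
\begin{equation}\label{pointwise}
 \ip{Sb}b\le(1-\eta)\beta^{-1}\ip{Bb}b+n^{1-c_1}.
\end{equation}

We multiply \eqref{pointwise} by $\theta$ and take expectations.
By H\"older's inequality and the moment bounds of Lemmas~\ref{mom} and~\ref{tails}, the exceptional event contributes $\tO(n^{1-c_1})$.
The same bounds, with \eqref{newiso} and \eqref{quad}, give
\[ \E\,\theta\ip{Nb}b=\tr N(B^{-1}-I)+\tO(n^{0.95})\qquad\text{for }N=B,\,S. \]
Hence
\[ \tr(I-B)(B+\eta\beta I)^{-1}\le(1-\eta)\frac{n(1-\beta)}\beta+\tO(n^{1-c_1}). \]
The function $t\mapsto(1-t)/(t+\eta\beta)$ is convex, so the left side is at least $n(1-\beta)/((1+\eta)\beta)$.
Since $(1+\eta)^{-1}>1-\eta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{A}]
We claim that $\mu(A_s)$ is negligible for $s=n^{1-c_1}$.
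Otherwise Lemma~\ref{cost} applies to $A=A_s$ along a subsequence.
Now $\beta\ge1-o(1)$ and $\|B\|\le1+o(1)$.
So \eqref{bar} for $\rho_U$, together with \eqref{gain}, gives with probability $1-o(1)$
\[ (1-\eta/4)\sqrt{\log n}\,|b|\le(1-\eta+o(1))\sqrt{\log n}\,|b|+\tO(n^{1/2-c_1}). \]
Thus $|b|\lex n^{1/2-c_1}$.
By \eqref{quad} with $N=M$, we then have $\kappa\le1+\tO(n^{-2c_1})$ with $\rho$-probability $1-o(1)$.
This contradicts the definition of $A_s$.

By Lemma~\ref{tails}, $\mu(A_{s_0})$ is negligible.
Then \eqref{omega} gives $\omega\lex d^2+\sqrt\omega$, so $s_0\lex d^2$. By \eqref{newiso},
\begin{equation}\label{MB}
 \tr(MB^{-1})=n\,\E\theta\kappa\le n+s_0+1.
\end{equation}
Since $\beta^{-1}\le\tr B^{-1}/n$, \eqref{M} and \eqref{MB} imply $1-\beta\lex\epsilon+d^2/n$.
Therefore $d\lex1+\epsilon d^2\lex1+n^{-c_1}d$. We conclude that
\[ d\lex1,\qquad s_0\lex1. \]

By \eqref{thk}, $\theta^{-1}\le1+n^{-1+o(1)}$ outside a $\mu$-negligible set. This is the first assertion.
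The eigenvalues of $MB^{-1}$ are at least $1-n^{-1+o(1)}$, so \eqref{MB} gives $\|B^{-1}\|\lex1$.
Applying \eqref{bar} to $\nu(\cdot\mid y_e>t)$ gives $\nu(y_e>t)\le e^{-at+n^{o(1)}}$ for all $e$ and $t>0$, whence $\|\Cov\nu\|\lex1$.
Since $\|B\|+\|B^{-1}\|\lex1$, the bounds for $M$ and $\Cov\nu$ persist in the original coordinates, and \eqref{poly} gives the bounds for $h$.

Finally, the integral $\int h^{-n}\dd\sigma$ in the original coordinates equals $(2\pi)^{-n/2}Z_\psi\sqrt{\det B}$. By \eqref{M} and \eqref{MB},
\[ \log\det B\ge\log\det M-\big(\tr(MB^{-1})-n\big)\ge-n^{o(1)}. \]
The first bound in \eqref{dens} completes the proof.
\end{proof}

\subsection{Local rigidity}

We return to the original coordinates, in which \eqref{BL} and \eqref{Dw} hold with $B=I$ and $\theta=h(x)^2$.
Put $q=n+\delta$.
The aim is to bound every error term by a small multiple of $\E|\nabla h|^2$.

\begin{proof}[Proof of Lemma~\ref{B}]
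Let
\[ \Xi=X-\theta Y=\sqrt R\,\nabla h(x),\qquad \zeta=\E|\Xi|^2=n\,\E|\nabla h|^2. \]
Then $Dw=-\delta\,\Xi/R$ and $\ip\Xi X=|\Xi|^2$.
So $\E|Dw|^2\le2\epsilon^2\zeta$, and the first equality in \eqref{trQ} gives $\E\tr Q\le2\epsilon\zeta$.

We first estimate $V=\E|H-M|^2$. By \eqref{BL} and \eqref{Dw},
\[ V\le\ip M{\E Q}+\epsilon'\,\E\Big\langle H-M,\ H-\theta I-\frac2R\big(X\otimes X-\theta^2Y\otimes Y\big)\Big\rangle. \]
Since $\tr H=n\theta+\Delta(h^2/2)$, with $\Delta$ the spherical Laplacian, integration by parts against $h^{-q}\sigma$ yields
\[ -\E(\theta-1)\tr H=-n\Var\theta+\E\big[(q-(q-2)\theta)|\nabla h|^2\big]\le2\zeta. \]
Also $|X\otimes X-\theta^2Y\otimes Y|/R\le2(\max h)|\nabla h|\lex\sqrt n\,|\nabla h|$.
Thus $V\lex\epsilon(\zeta+V+\sqrt{V\zeta})$, that is,
\begin{equation}\label{V}
 V\lex\epsilon\zeta.
\end{equation}

Let $f=X-MY$, so that $Df=H-M$.
By \eqref{basic}, $\E\,\Xi\otimes Y=0$. Hence $\zeta=\E\ip\Xi f$ and $\zeta\le\E|f|^2$.
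Since $\E f=\E Dw$, it follows that $\zeta\le2\Var_\mu f$.

We transfer this variance to $\nu$. By Lemma~\ref{A}, for $t\ge\tau/2$,
\begin{equation}\label{upper}
 \nu(h>1+t)\le(1+t)^{-n}e^{n^{o(1)}}\sigma(h>1+t)\le e^{-n^{0.3}}\sigma(h>1+t).
\end{equation}
Recall that $\dd\mu/\dd\nu=h^{-\delta}/\int h^{-\delta}\dd\nu$ and $\delta\tau\to0$.
As $\nu(h\le1+\tau)\to1$ and $\mu(h\ge1-\tau)\to1$, the denominator tends to $1$.
So $\mu\le2\nu$ on $\{h\ge1-\tau\}$, and $\nu\le2\mu$ on $\{h\le1+2\tau\}$.

Let $\chi$ be the piecewise linear function of $h(x)$ that equals $1$ for $h\le1+\tau$ and $0$ for $h\ge1+2\tau$.
The quantities $h^{\pm1}$, $|\nabla h|$ and $|f|/|Y|$ are bounded by a fixed power of $n$.
Hence Lemma~\ref{lc}(a) gives
\[ \Var_\nu(\chi f)\lex V+n^C\nu(h>1+\tau). \]
Bound $\Var_\mu f$ by $\E|f-\int\chi f\dd\nu|^2$, and split according to whether $|h-1|\le\tau$.
Absorbing $V$ by \eqref{V}, we arrive at
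\begin{equation}\label{close}
 \zeta\le n^C\big(\mu(h<1-\tau)+\nu(h>1+\tau)\big).
\end{equation}
In particular, $\zeta$ is negligible.

It remains to bound the right side of \eqref{close} by $\zeta$.
Choose $h_*$ so that $\Phi=(h/h_*)^{-q/2}$ satisfies $\int\Phi^2\dd\sigma=1$. Then $\Phi^2\sigma$ is the law of $x$ under $\mu$.
The Poincar\'e inequality on the sphere gives
\[ \int(\Phi-1)^2\dd\sigma\le2\Var_\sigma\Phi\le n^C\zeta. \]
We have $|\Phi-1|\ge1/4$ where $|h/h_*-1|>1/n$, and $1/4\le\Phi^2\le4$ elsewhere. So the set
\[ \mathcal B=\{|h/h_*-1|>1/n\}\cup\{|\nabla h|>n^{-3}\} \]
satisfies $\sigma(\mathcal B)\le n^C\zeta$, and $\mu(\mathcal B^c)\ge1/5$.
Since $\mu(|h-1|>\tau/2)\to0$, we get $|h_*-1|\le\tau/2+2/n$.
Thus $\{h>1+\tau\}\subset\mathcal B$, and \eqref{upper} yields
\begin{equation}\label{one}
 \nu(h>1+\tau)\le e^{-n^{0.3}}\sigma(\mathcal B).
\end{equation}

For $0<\alpha<\pi/2$, let $E_\alpha=\{h\le(1-2/n)h_*\cos\alpha\}\subset\uS$.
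If this set is nonempty, then $\cos\alpha\ge1/(2n)$.
Its $\alpha$-neighborhood lies in $\mathcal B$.
Indeed, if $z\notin\mathcal B$ is within angle $\alpha$ of $x$, convexity gives
\[ h(x)\ge\ip{h(z)z+\nabla h(z)}x\ge(1-1/n)h_*\cos\alpha-n^{-3}>(1-2/n)h_*\cos\alpha. \]
Let $r$ be the radius of a spherical cap of measure $\sigma(\mathcal B)$.
This measure is negligible, so $\cot r/\sqrt{(\log n)/n}\to\infty$. In particular $(n-2)\cot r\ge\delta+2+\sqrt n$.
By the spherical isoperimetric inequality, $\sigma(E_\alpha)$ is at most the measure of a cap of radius $(r-\alpha)_+$.
For $\alpha\le t\le r$ we have $\sin(t-\alpha)\le\sin t\cos\alpha\,e^{-\cot r\tan\alpha}$.
Using also $-\log\cos\alpha\le\tan\alpha$, we obtain
\[ \sigma(E_\alpha)\le\sigma(\mathcal B)(\cos\alpha)^{n-2}e^{-(n-2)\cot r\tan\alpha}\le\sigma(\mathcal B)(\cos\alpha)^qe^{-\sqrt n\tan\alpha}. \]

The set $\{h<1-\tau\}$ is covered by at most $n^2$ layers
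\[ E_\alpha\cap\{h>(1-3/n)h_*\cos\alpha\},\qquad\cos\alpha\le1-\tau/3. \]
On such a layer, $\Phi^2\le C(\cos\alpha)^{-q}$ and $\sqrt n\tan\alpha\ge\frac12n^{0.2}$. Therefore
\begin{equation}\label{two}
 \mu(h<1-\tau)\le Cn^2e^{-n^{0.2}/2}\sigma(\mathcal B).
\end{equation}
Inserting \eqref{one} and \eqref{two} into \eqref{close} gives $\zeta\le\zeta/2$.
Hence $\nabla h\equiv0$.
\end{proof}

\section{Nonuniqueness}\label{sec4}

Let $\mathcal G$ be the symmetry group of a regular simplex or of a cube centered at the origin.
Let $v_1,\dots,v_N$ be the unit normals of the facets, so that $N\le2n$.
For a $\mathcal G$-invariant convex body $K$ and $q>0$, set
\[ J_q(K)=\Big(\frac{\vol K}{\vol B^n}\Big)^{1/n}\Big(\int h_K^{-q}\dd\sigma\Big)^{1/q}, \]
where $B^n$ is the unit ball.
This functional is invariant under dilations and equals $1$ on centered balls.

We need two lemmas. The first is the usual variational principle in a symmetry class (compare \cite{And00,CW}).
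The second supplies a competitor far from the ball.

\begin{lemma}\label{var}
If $J_q(K)>1$ for some $\mathcal G$-invariant $K$, then \eqref{main} with $p=-q$ has a nonconstant positive $\mathcal G$-invariant solution.
\end{lemma}

\begin{lemma}\label{test}
Let $\delta=(1+\eta)c_*\sqrt{n\log n}$. For all large $n$, some $\mathcal G$-invariant $K$ has $J_{n+\delta}(K)>1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By H\"older's inequality, $J_q(K)$ is nondecreasing in $q$.
So the body of Lemma~\ref{test} satisfies the hypothesis of Lemma~\ref{var} for every $q\ge n+\delta$.
\end{proof}

\subsection{The variational problem}

\begin{proof}[Proof of Lemma~\ref{var}]
The group $\mathcal G$ acts irreducibly, so the John ellipsoid of an invariant body is a centered ball.
After a dilation, each invariant body therefore lies between $B^n$ and $nB^n$.
By Blaschke's selection theorem, $J_q$ has a maximizer $K$ among invariant bodies, and $K$ is not a ball.

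Let $h=h_K$, let $f$ be continuous and invariant, and let $K_t$ be the Wulff shape of $h+tf$.
Since $h_{K_t}\le h+tf$, the function
\[ t\mapsto(\vol K_t)^{q/n}\int(h+tf)^{-q}\dd\sigma \]
has a maximum at $t=0$.
By Aleksandrov's lemma \cite[Section 7.5]{Sch}, $\frac{\dd}{\dd t}\vol K_t|_{t=0}=\int f\dd S_K$, where $S_K$ is the surface area measure. Hence
\[ \frac{\int f\dd S_K}{n\vol K}=\frac{\int fh^{p-1}\dd\sigma}{\int h^p\dd\sigma}. \]
Both measures are invariant, so $S_K$ is a multiple of $h^{p-1}\sigma$.
A dilate of $h$ is thus a positive weak solution of \eqref{main}, and it is smooth as recalled in Section~\ref{sec2}.
\end{proof}

\subsection{A truncated ball}

\begin{proof}[Proof of Lemma~\ref{test}]
Put $q=n+\delta$, $r=(1-n^{-1/5})\sqrt n$ and $s=\sqrt{\log n}/r$, and define
\[ K=\{z\in B^n:\ |\ip z{v_i}|\le s\ \text{ for all }i\}. \]
Let $G\sim\gamma$. By \v Sid\'ak's inequality \cite{Sid},
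\[ \PP\big(|\ip G{v_i}|\le\sqrt{\log n}\ \text{ for all }i\big)\ge(1-2n^{-1/2})^{2n}\ge e^{-5\sqrt n}, \]
while $\PP(|G|<r)\le e^{-cn^{3/5}}$.
If the first event occurs and $|G|\ge r$, then $G/|G|\in K$. Therefore
\begin{equation}\label{volume}
 \frac{\vol K}{\vol B^n}\ge\sigma(K\cap\uS)\ge\tfrac12e^{-5\sqrt n}.
\end{equation}

If $x\in\uS$ makes an angle $\alpha<\pi/2$ with $v_1$, then
\[ h_K(x)\le s\cos\alpha+\sin\alpha\le e^{s\cot\alpha}\sin\alpha. \]
Under $\sigma$, this angle has density at least $\pi^{-1}\sin^{n-2}\alpha$.
Let $t_*$ attain the minimum in \eqref{cstar}, and integrate over $t_*\le\cot\alpha\le t_*+1/n$. This gives
\[ \int h_K^{-q}\dd\sigma\ge\frac cn(1+t_*^2)^{\delta/2}e^{-qs(t_*+1/n)}. \]
We have $qs=(1+o(1))\sqrt{n\log n}$ and $\frac\delta2\log(1+t_*^2)=\delta t_*/c_*$.
Together with \eqref{volume}, this yields
\[ q\log J_q(K)\ge(\eta-o(1))\,t_*\sqrt{n\log n}, \]
which is positive for large $n$.
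\end{proof}

\end{document}
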